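# Coexistence of competing species is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every sufficiently large fixed number of species, no algorithm decides whether a Ricker or Lotka–Volterra competition model in a random environment is positive recurrent or transient. The same holds for permanence of the deterministic models. Moreover, no finite system of polynomial inequalities characterizes coexistence, even for generic interaction matrices. The proof also settles the conjectures of Gamarnik and Katz that positive recurrence of reflected Brownian motion in an orthant, and global stability of its fluid model, are undecidable.

## 1. Introduction

Let $A=(a_{ij})$ be an $N\times N$ matrix with positive entries. On $(0,\infty)^N$ consider the Ricker and Lotka–Volterra competition models

$$X_i(n+1)=X_i(n)\exp\big(1-(AX(n))_i+Y_{n,i}\big),\tag{R}$$

$$\mathrm d\log X_i(t)=\big(1-(AX(t))_i\big)\,\mathrm dt+\mathrm dW_i(t).\tag{LV}$$

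Write $|\cdot|$ for the $\ell^1$ norm. The vectors $Y_n$ are i.i.d. and centred, have a positive continuous density, and satisfy $Ee^{2|Y_n|}<\infty$. The process $W$ is a centred Brownian motion with nonsingular covariance. We also allow zero noise, which gives four models in all.

*Coexistence* means, with noise, that the process is positive recurrent and its law converges in total variation to a unique stationary law. Without noise it means permanence: some compact subset of $(0,\infty)^N$ eventually contains every orbit.

*Exclusion* means that $\limsup_{t\to\infty} t^{-1}\log X_N(t)<0$ can occur. Without noise, we require this for a nonempty open set of initial states. With noise, we require it with positive probability from every initial state, and we also require transience: almost surely the process leaves every compact set for good.

### Previous results

Ferriere, Guionnet and Kurkova [FGK] classified the one-species model (R) as transient, null recurrent or positive recurrent, and estimated the time spent in rarity. For two competitors they proved transience criteria and conjectured recurrence in the remaining case. They asked how these results extend to multispecies communities.

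Persistence theory has since given sufficient conditions for coexistence in every dimension, in terms of invasion growth rates [SBA, HN, HNC]. For deterministic models see [HSi, HSc]. Hening, Nguyen and Schreiber [HNS] classified generic three-species diffusions; for (LV) their answer is a finite list of polynomial inequalities. Ramirez Osorio [RO] recently found an exact criterion for Volterra–Lyapunov stable matrices, and notes that none is known for general networks.

There is a parallel problem for reflected Brownian motion in an orthant. Stability of the fluid model implies positive recurrence [DW], and the classification is complete up to dimension three [BDH]. Gamarnik and Katz [GK] proved that stability of the fluid model *from a given initial state* is undecidable when the dimension is unbounded. They conjectured that this persists in a fixed dimension, and that global fluid stability and positive recurrence are also undecidable.

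Undecidability is also known for reachability and basin probabilities in replicator dynamics [AFP, Hi], for stability of polynomial vector fields [Ko, SLL], and for stationarity of signed Hawkes processes [BK]. These results do not cover coexistence or reflected Brownian motion.

### New results

There is an integer $N_0$ such that the following statements hold for every $N\ge N_0$.

**Theorem A.** *An algorithm assigns to each Turing machine a rational $N\times N$ matrix $A$, with entries in $[0.99,1.01]$, such that in all four models and for every noise as above:*

- *if the machine halts, there is coexistence;*
- *if it does not halt, there is exclusion.*

*In particular, positive recurrence, transience and permanence are undecidable for $N$ competing species.*

**Theorem B.** *For the same matrices, reflected Brownian motion in $\mathbb R_+^N$ with drift $-\mathbf 1$, reflection matrix $A$ and any nonsingular covariance is positive recurrent if and only if the machine halts. The same equivalence holds for global stability of the fluid model, and for its stability from a rational initial state computed along with $A$.*

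This proves the three conjectures of [GK] just mentioned.

The matrices in Theorem A are finely tuned, so one might still hope for a formula valid for generic $A$. There is none.

**Theorem C.** *Let $S\subset\mathbb R^{N\times N}$ be semialgebraic, or more generally definable in an o-minimal expansion of the real field. Then $S$ misclassifies a nonempty open set $O$ of positive matrices. That is, either $O\subset S$ and all matrices in $O$ give exclusion, or $O\cap S=\emptyset$ and all give coexistence.*

For generic $A$, invasion rates are rational functions of the entries. So no finite Boolean combination of inequalities built from invasion rates by arithmetic, $\exp$ and $\log$ characterizes coexistence, even generically.

**Corollary D.** *In (R) with standard Gaussian noise, fix a rational threshold $a>0$ and start from $\frac a2\mathbf 1$. Let $\tau_a=\inf\{n\ge1:X_N(n)\ge a\}$ be the time of rarity. For the coexisting matrices of Theorem A, $E\tau_a$ is finite, but it is not bounded by any computable function of $A$.*

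Our $N_0$ is large and we have not tried to reduce it. The results say nothing about small $N$.

### Method

At large scales, $-\log X$ solves a Skorokhod problem with reflection matrix $A$ (Section 2). Related correspondences appear in [HSV, OO]. We build a Skorokhod problem in which a rock–paper–scissors cycle acts as the clock of a computer (Section 4). The clock expands while the computation continues and contracts after it stops.

Two things must be ensured. In the halting case, the computation must stop from *every* state. For this we adapt Hooper's recursion [Ho] (Section 3), whose use in stability problems goes back to [BBKT] and related work. In the other case, the computation must survive the noise forever. It does so because the clock expands geometrically, while the precision needed grows subexponentially.

A cyclic clock and paired coordinates already appear in [GK]. The broad strategy of passing a computation from a fluid model to a random system is also used in [BK].

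## 2. Skorokhod problems and population dynamics

Constants $C$ may change from line to line and never depend on the path.

### 2.1 Preliminaries

A square matrix $R$ is *completely-S* if and only if every nonzero $x\ge0$ has an index $i$ with $x_i>0$ and $(Rx)_i>0$ [CPS, §3.9]. Positive matrices qualify.

Let $e$ be continuous with $e(0)=0$. A *solution of $(\mu,R)$ with error $e$* is a continuous path $z\ge0$ such that

$$z(t)=z(0)+\mu t+R\ell(t)+e(t).$$

Here each *regulator* $\ell_i$ is continuous, nondecreasing, starts at $0$, and increases only when $z_i=0$. A *fluid path* is a solution with $e=0$. If $z$ is a solution, so is $t\mapsto z(s+Mt)/M$, with correspondingly rescaled error.

For completely-S matrices, solutions exist from every initial state, though they need not be unique. On every interval they satisfy

$$\operatorname{osc}z+\operatorname{osc}\ell\le C\operatorname{osc}(\mu t+e(t)).\tag{1}$$

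Both facts are from [BE]. By (1), solutions with bounded initial states and errors tending locally uniformly to zero have subsequences converging to fluid paths. We refer to this as *compactness*.

Fluid paths are Lipschitz. Writing $x=\dot\ell$, we have almost everywhere

$$z_i>0\Rightarrow x_i=0,\qquad z_i=0\Rightarrow\dot z_i=0.$$

All statements about rates below hold almost everywhere.

Call $(\mu,R)$ *stable* if every fluid path visits $0$. For $\alpha\in\{3/4,1\}$, call it *$\alpha$-unstable* if there are $w\ge0$ and $\delta>0$ with the following property: whenever $|z(0)-w|\le\delta$ and $|e(t)|\le\delta(1+t)^\alpha$ for all $t$, the last coordinate satisfies $\liminf z_{\rm last}(t)/t>0$. Note that $1$-instability implies $3/4$-instability.

**Lemma 1.** *If $(\mu,R)$ is stable, every solution satisfies $|z(t)|\le C\sup_{s\le t}|e(s)|$ for $t\ge C|z(0)|$. In particular, fluid paths are eventually zero.*

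*Proof.* By compactness there are $\tau,\delta_1>0$ such that

$$|z(0)|=1,\quad \sup_{[0,\tau]}|e|\le\delta_1\quad\Longrightarrow\quad\min_{[0,\tau]}|z|\le\tfrac12.\tag{2}$$

Otherwise some fluid path would have $|z|\ge1/2$ forever.

Fix $t\ge2\tau|z(0)|$ and any $b>2\delta_1^{-1}\sup_{[0,t]}|e|$. By scaling, if $|z(s)|\ge b$ and $s+\tau|z(s)|\le t$, the norm is halved by time $s+\tau|z(s)|$. Repeated halving shows that $|z|\le b$ somewhere in $[0,t]$. The last such time $s$ satisfies $t-s<\tau b$. Hence (1) gives $|z(t)|\le Cb$. ∎

**Lemma 2.** *Among positive matrices $A$, stability and $1$-instability of $(-\mathbf 1,A)$ are open conditions.*

*Proof.* Consider a solution for $A'$ near $A$. At the last point of increase $s\le t$ of $\ell_i$, we have $0=z_i(s)\ge-s+a'_{ii}\ell_i(t)+e_i(s)$. Thus $|\ell(t)|\le C(t+\sup_{[0,t]}|e|)$, uniformly in $A'$.

The same path is a solution for $A$ with error $e+(A'-A)\ell$. This proves openness of $1$-instability. If $A$ is stable, then (2) and scaling show that fluid paths for $A'$ halve their norm within time $\tau|z|$. They therefore reach $0$. ∎

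### 2.2 Reduction to positive matrices

The next construction resembles the classical correspondence between Lotka–Volterra and replicator equations [HSi].

**Lemma 3.** *Let $R$ be completely-S, and take $\kappa>0$ small enough that*

$$A=\mathbf 1\mathbf 1^{\mathsf T}+\kappa\begin{pmatrix}0&0\\ \mu&R\end{pmatrix}$$

*is positive. If $(\mu,R)$ is stable, or $\alpha$-unstable, then so is $(-\mathbf 1,A)$.*

*Proof.* Give the new coordinate index $0$. A solution $(z_0,z)$ satisfies

$$\begin{aligned}z_0(t)&=z_0(0)-t+\ell_0+|\ell|+e_0,\\ z(t)&=z(0)+\kappa(\mu\ell_0+R\ell)+(z_0(t)-z_0(0)-e_0)\mathbf 1+e.\end{aligned}\tag{3}$$

The function $\max_i\min(x_i,(Rx)_i)$ is continuous and positive on the unit simplex. So there is $c>0$ such that every nonzero $x\ge0$ has an index with $x_i>0$ and $(Rx)_i\ge c|x|$.

On a fluid path with $z_0>0$ and $x\neq0$, this index gives $0=\dot z_i\ge-1+(1+\kappa c)|x|$. Hence, whether or not $x=0$,

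$$\dot z_0=-1+|x|\le-\frac{\kappa c}{1+\kappa c}\quad\text{when }z_0>0.\tag{4}$$

So $z_0$ is eventually zero. After that, (3) and (1) show that increments of $\ell_0$ are comparable to increments of $t$. In the time $\ell_0$, the path $z/\kappa$ is a fluid path of $(\mu,R)$. This proves the statement about stability.

Next we show that every solution satisfies

$$z_0(t)\le z_0(0)+C\sup_{[0,t]}|(e_0,e)|.\tag{5}$$

We claim that for some $\delta_2>0$ the following holds: if $z_0>0$ on $(s,t)$ and the error oscillates there by at most $\delta_2(t-s)$, then $z_0(t)<z_0(s)$.

To see this, scale to $[0,1]$. Since $A$ is positive, no coordinate falls by more than $2$. Without changing the regulators, we may therefore set $z_0(0)=3$ and lower every larger initial coordinate to $3$. If the claim failed, compactness would now contradict (4).

Apply the claim with $s$ the last zero of $z_0$ before $t$, or $s=0$ if there is none. Either $z_0(t)\le z_0(0)$, or $t-s\le C\sup|(e_0,e)|$ and (1) applies. This proves (5).

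Now let $(\mu,R)$ be $\alpha$-unstable at $w$. Start within $\delta$ of $(0,\kappa w)$, with error at most $\delta(1+t)^\alpha$. By (3) and (5),

$$z(t)/\kappa=z(0)/\kappa+\mu\ell_0+R\ell+O(\delta(1+t)^\alpha).$$

By (1), $|\ell|\le C(\ell_0+\delta(1+t))$. Also $t=\ell_0+|\ell|+O(\delta(1+t))$. So for small $\delta$, $1+\ell_0(t)$ is comparable to $1+t$. In the strictly increasing time $t'=\ell_0(t)+\delta t/(1+t)$, the path $z/\kappa$ solves $(\mu,R)$ with error $O(\delta(1+t')^\alpha)$. Its last coordinate therefore grows linearly. ∎

### 2.3 Transfer to the population models

**Proposition 4.** *Let $A$ be positive. If $(-\mathbf 1,A)$ is stable, all four models have coexistence, and the reflected Brownian motion is positive recurrent. If it is $3/4$-unstable, all four models have exclusion, and the reflected Brownian motion is not positive recurrent.*

*Proof.* **Approximation.** Put $Z=-\log X$. For (R), put $W(n)=\sum_{k<n}Y_k$, interpolate $Z$ and $W$ linearly, and set $X(t)=X(\lfloor t\rfloor)$. In all models,

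$$Z(t)=Z(0)-t\mathbf 1+A\int_0^tX-W(t).$$

Let $\Delta_0(t)$ be the maximum of $2\log(2+t)$, of $\sup_{s\le t+1}|W(s)|$, and, for (R), of $\max_{n\le t}e^{|Y_n|}$. Put $\Delta(t)=\int_t^{t+1}\Delta_0$, a continuous nondecreasing majorant of $\Delta_0$. Doob's inequality and the moment assumption give $E\Delta(t)=O(\sqrt t)$. Markov's inequality and Borel–Cantelli along powers of two give $\Delta(t)=o(t^{3/4})$ almost surely.

In (R) we have $X_i(n+1)\le e^{|Y_n|}/a_{ii}$. In (LV), the function $e^{t+W_i}/X_i$ has derivative at least $a_{ii}e^{t+W_i}$. Integrating over $[t-1,t]$ gives

$$X_i(t)\le a_{ii}^{-1}\exp\Big(1+\sup_{t-1\le s\le t}|W(t)-W(s)|\Big).$$

So in all models, $E|X(t)|\le C$ and $Z_i(t)\ge-C\Delta(t)$ for $t\ge1$. Also

$$\sup_{t\le1}|Z(t)-Z(0)|\le C(|X(0)|+\Delta(1)).\tag{6}$$

This is immediate for (R). For (LV), use that $\exp(a_{ii}\int_0^tX_i)$ has derivative at most $a_{ii}X_i(0)e^{t+W_i}$.

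For $t\ge1$ we have $|Z(t)+\log X(t)|\le C_0\Delta(t)$; the left side is just the interpolation error. Define

$$z_i(t)=\big(Z_i(t)-(C_0+1)\Delta(t)\big)^+,\qquad \ell_i(t)=\int_1^tX_i(s)\,1_{\{X_i(s)\ge(2+s)^{-2}\}}\,\mathrm ds.$$

Then $\ell_i$ increases only when $z_i=0$, and the omitted part of $\int_1^t X_i$ is at most $1$. Hence $z$ solves $(-\mathbf 1,A)$ on $[1,\infty)$, with

$$|z(t)-Z(t)|+|e(t)|\le C\Delta(t).\tag{7}$$

**Stable case.** Let $V(x)=1+|x|+|\log x|$. Start from $x$, and put $n=\lceil C'V(x)\rceil$ with $C'$ large. Then $|Z(n)|\le C\Delta(n)$. If $\Delta(1)\le V(x)$, this follows from (6), (7) and Lemma 1. Otherwise $n\le C\Delta(1)$, and it follows from (6), (7) and (1). Therefore

$$E_xV(X(n))\le C\sqrt{V(x)}.\tag{8}$$

Without noise, iterating (8) gives an eventual bound on $V$ at the sampling times, independent of $x$. Between those times use (1), (6) and (7). This proves permanence.

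With noise, the right side of (8) is at most $V(x)/2$ outside a compact set $\mathcal C$. Summing a geometric series bounds the mean entrance time of the chain $(X(n))$ into $\mathcal C$ by $CV(x)$. By (6), mean return times to $\mathcal C$ are bounded on $\mathcal C$.

The time-one transition density is positive and continuous. Thus the chain is irreducible and aperiodic, and $\mathcal C$ is a small set. It follows that the chain is positive Harris recurrent, converges in total variation, and hits every set of positive Lebesgue measure in finite mean time [MT, Chapters 10, 11, 13]. For (LV), uniqueness of the stationary law and contraction of total variation extend the convergence to real times.

For reflected Brownian motion, apply Lemma 1 and the theorem of [DW]: attraction of all fluid paths to the origin implies positive recurrence.

**Unstable case.** Take $|Z(0)-Mw|<1$. For large $M$, the event $\{\Delta(t)\le(M+t)^{3/4}\text{ for all }t\}$ has probability at least $1/2$. On this event, $z(1+Mt)/M$ starts within $CM^{-1/4}$ of $w$ and has error at most $CM^{-1/4}(1+t)^{3/4}$. So for large $M$, the event $\mathcal E=\{\liminf Z_N(t)/t>0\}$ has probability at least $1/2$ from an open set of states.

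With noise, positivity and continuity of the density make $P_x(\mathcal E)$ bounded below on compact sets. By Lévy's zero–one law, $P_{X(t)}(\mathcal E)\to1_{\mathcal E}$. Hence $X$ leaves every compact set for good, both on $\mathcal E$ and off it.

Reflected Brownian motion is a solution with Brownian error. The same scaling shows that from $Mw$ it tends to infinity with positive probability. ∎

## 3. Programs

A *program* consists of the following data:

- finitely many disjoint closed boxes $Q_i\subset[0,1]^d$;
- affine maps $f_i:Q_i\to[0,1]^d$, which together define a partial map $f$;
- a margin $\gamma>0$ and a starting point $s_0$.

The *core* is the set of points that lie in some box at distance at least $\gamma$ from all its faces. The program is *mortal* if $f$ has no infinite orbit, from any point. For $0<\theta\le1$, it is *$\theta$-robust* if there is $\delta>0$ such that every finite sequence starting at $s_0$ with $|s_{n+1}-f(s_n)|\le\delta\theta^n$ lies in the core.

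**Lemma 5.** *From $m\in\mathbb N$ one can compute a rational program whose dimension and number of boxes do not depend on $m$. It is mortal if the $m$-th Turing machine halts. Otherwise it is $\theta$-robust for every $\theta<1$.*

*Proof.* We use Hooper's idea of restarting a computation recursively between its steps [Ho], and undo computations as in [KO].

**Stack machines.** A configuration is a tuple of finite or infinite words, called stacks, over a finite alphabet. A rule replaces specified prefixes $(v_j)$ of the stacks by words $(v'_j)$. There are finitely many rules, at most one applies to any configuration, and the machine halts if none applies. The finite control is stored as the top letter of one stack.

Stack machines simulate Turing machines. Fix one, $U$, with computable finite configurations $\iota_m$ such that $U$ halts from $\iota_m$ exactly when the $m$-th Turing machine halts.

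The new machine has the stacks of $U$, a control stack, a history stack, and two counter stacks $P_0,P_1$. It uses four operations:

- OPEN pushes on each stack of $U$ a separator, unused by $U$, and then the corresponding word of $\iota_m$.
- CLOSE pops exactly these words and separators.
- FORWARD applies a rule of $U$ and pushes its name on the history stack.
- BACK pops a rule name and applies the inverse of that rule.

For $i=0,1$, the procedure $S_i$ is:

1. OPEN.
2. While the top of $P_{1-i}$ is $1$: pop it; call $S_{1-i}$; push $1$ on $P_i$; FORWARD.
3. While the top of $P_i$ is $1$: pop it; call $S_{1-i}$; push $1$ on $P_{1-i}$; BACK.
4. CLOSE and return.

The main loop repeatedly pushes $1$ on $P_1$ and calls $S_0$. A call of $S_i$ pushes a return address, which is a letter other than $1$, on $P_i$. Returning pops this address. The machine halts whenever an instruction is impossible. Only the words in OPEN and CLOSE depend on $m$, so the number of rules does not.

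The *argument* of a call of $S_i$ is the number of $1$'s on top of $P_{1-i}$. Induction on $n$ gives the following. If $U$ can make $n$ steps from $\iota_m$, a call with argument $n$ makes subcalls with arguments $0,\dots,n-1,n-1,\dots,0$ and returns with the stacks restored. If $U$ halts after $n_*$ steps, a call with argument greater than $n_*$, finite or infinite, halts.

**Mortality.** Suppose that $U$ halts after $n_*$ steps, but the new machine has an infinite run from some configuration. Every call made during this run has argument at most $n_*$ and returns. Erase these completed calls from the run.

Successive iterations of loop 2, or of the main loop, have increasing arguments. Those of loop 3 have decreasing arguments. So no loop lasts forever, and the run contains infinitely many returns not matched by a call in the run.

Suppose the $k$-th such return resumes $S_i$, with $n_k$ ones on top of $P_i$. Before the next such return, a $1$ is pushed, and loop 3 moves all the ones on top of $P_i$ to $P_{1-i}$. Hence $n_{k+1}\ge n_k+1$. For large $k$, loop 3 makes a call with argument at least $n_k-1>n_*$. This is a contradiction.

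**The nonhalting run.** Suppose $U$ does not halt. Start in the main loop with only a bottom marker on each counter stack. The run $(\omega_n)$ is infinite. Round $j$ takes at least $2^j$ steps. Its recursion depth is at most $j+1$, and each active call occupies $O(j)$ letters. The total length of $\omega_n$ is therefore $|\omega_n|=O(\log^2(n+2))$.

**Encoding.** Choose rational affine maps $\phi_a$, one per letter, with common slope $\lambda>0$ and with disjoint images $\phi_a[0,1]\subset[1/4,3/4]$. Put $\phi_{a_1\cdots a_k}=\phi_{a_1}\circ\dots\circ\phi_{a_k}$. Represent each rule by the box $\prod_j\phi_{v_j}[0,1]$ and the map $(\phi_{v'_j}\circ\phi_{v_j}^{-1})_j$.

For $s\in[0,1]$, the words $v$ with $s\in\phi_v[0,1]$ are the prefixes of one finite or infinite word $\omega(s)$. Moreover $\omega(\phi_v(s))=v\,\omega(s)$. Hence the boxes are disjoint, and every orbit of $f$ yields a run of the machine. This proves mortality in the halting case.

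Let $\gamma=\lambda^b/4$, where $b$ bounds the lengths of the $v_j$. Let $s_0=\phi_{\omega_0}(\frac12\mathbf 1)$, with the maps applied coordinatewise. In the nonhalting case, write a perturbed orbit as $s_n=\phi_{\omega_n}(\zeta_n)$. If $\zeta_n\in[1/4,3/4]^d$, then $s_n$ is in the core and $f(s_n)=\phi_{\omega_{n+1}}(\zeta_n)$. Thus

$$|\zeta_{n+1}-\zeta_n|\le\delta\theta^n\lambda^{-|\omega_{n+1}|}.$$

For $\theta<1$ and small $\delta$, these bounds sum to less than $1/4$. Robustness follows by induction. ∎

## 4. A Skorokhod problem that runs a program

**Proposition 6.** *Fix the dimension and number of boxes of a program. In every sufficiently large dimension there are data $(\mu,R)$, depending semialgebraically on the program and on a parameter $\varepsilon$, such that for all sufficiently small $\varepsilon>0$:*

1. *$R$ is completely-S.*
2. *If the program is mortal, $(\mu,R)$ is stable.*
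3. *If it is $\theta$-robust for all $\theta<1$, then $(\mu,R)$ is $3/4$-unstable. If it is $1$-robust, then $(\mu,R)$ is $1$-unstable.*

*For a rational program, a suitable rational $\varepsilon$, the rational data $(\mu,R)$, and the point $w$ used in part 3 can be computed.*

The proof occupies this section.

### 4.1 A continuous extension of the program

Let $\xi=(v,s)\in\mathbb R\times\mathbb R^d$. The coordinate $v$ is a flag. For $Q_i=\prod_j[a_j,b_j]$, put

$$g_i(\xi)=\min\Big\{1,\ 2v,\ \frac{s_j-a_j}\gamma,\ \frac{b_j-s_j}\gamma\ :\ 1\le j\le d\Big\}.$$

Extend each $f_i$ affinely to $\mathbb R^d$, and define $G$ and $F=(F_0,\dots,F_d)$ by

$$G=\sum_i\min(1,2g_i)^+,\qquad F_0=\sum_i(2g_i-1)^+,\qquad F_j=\sum_i\min(f_i(s)_j,2g_i)^+.$$

At most one $g_i$ is positive, and then $s\in Q_i$. So these functions take values in $[0,1]$, and:

- **(F1)** If $v\le0$, then $F=0$ and $G=0$.
- **(F2)** If $F_0>0$, then $f(s)$ is defined, $G=1$ and $(F_1,\dots,F_d)=f(s)$.
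- **(F3)** If $v\ge1/2$ and $s$ is in the core, then $G=1$ and $F=(1,f(s))$.

Put $\eta=1/100$. Since $\min(a,b)=a-(a-b)^+$, there are linear forms $\Lambda_k$ such that, for $T>0$ and $\bar y\in\mathbb R^{d+1}$, the numbers $TF_j(\bar y/\eta T)$ and $TG(\bar y/\eta T)$ occur at fixed positions in the sequence

$$\bar\nu_k=\Lambda_k(T,\bar y,\bar\nu_1,\dots,\bar\nu_{k-1})^+.\tag{9}$$

The length of the sequence depends only on $d$ and the number of boxes. Let $L$ be the maximum of $1$ and the $\ell^1$ norms of the coefficient vectors of the $\Lambda_k$.

### 4.2 The construction

Put $\rho=1-\varepsilon$ and $K=2-\rho^3$. The *clock* has coordinates $p_j$ and regulators $\ell_j$, for $j=1,2,3$ modulo $3$. There are also two *timers*, $r$ and $h$. Their equations are

$$\begin{aligned}\mathrm dp_j&=-\mathrm dt+\mathrm d\ell_j+(1+\rho)\,\mathrm d\ell_{j+1}+2\varepsilon1_{\{j=3\}}\,\mathrm do_*,\\ \mathrm dr&=\mathrm d\ell_1-100(\mathrm d\ell_2+\mathrm d\ell_3)+\mathrm d\ell_r,\\ \mathrm dh&=\mathrm d\ell_1-100\,\mathrm d\ell_3+\mathrm d\ell_h.\end{aligned}$$

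The signal $o_*$ is defined below. The remaining coordinates form *cells*. Each cell has an input $I$, a gain $\beta$, and an output.

A *node* has one coordinate $\nu$ and output $\nu-I-\beta r$:

$$\mathrm d\nu=\mathrm dI+\beta(\mathrm dr-100\,\mathrm d\ell_3)+\mathrm d\ell_\nu.$$

A *latch holding in phase $j$* has two coordinates $q_\pm$ and output $I+q_+-q_-$:

$$\mathrm dq_\pm=\mp\tfrac12\mathrm dI+\beta(\mathrm d\ell_j-100\,\mathrm d\ell_{j+1}-100\,\mathrm d\ell_{j+2})+\mathrm d\ell_\pm.$$

A *limiter* also has two coordinates and output $I+q_+-q_-$:

$$\mathrm dq_\pm=\mp\tfrac12\mathrm dI-\beta\,\mathrm dt+\mathrm d\ell_\pm+(1-1/\beta)\,\mathrm d\ell_\mp.$$

The differentials of the three outputs are, respectively,

$$\mathrm d\ell_\nu-100\beta\,\mathrm d\ell_3,\qquad \mathrm d\ell_+-\mathrm d\ell_-,\qquad(\mathrm d\ell_+-\mathrm d\ell_-)/\beta.\tag{10}$$

We use the following cells, in this order. Vectors are wired componentwise.

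1. $d+1$ *input latches*, holding in phase 2, with inputs $c$ and outputs $y$.
2. One node $\nu_k$ for each term of (9), with input $\Lambda_k(h,-y,\nu_1,\dots,\nu_{k-1})$.
3. $d+2$ *readout nodes*, with inputs $-\nu_k$ for the positions $k$ computing $F_0,\dots,F_d,G$. Their outputs are $o=(o_0,\dots,o_d)$ and $o_*$.
4. $d+1$ *output latches*, holding in phase 3, with inputs $K\eta o$ and outputs $u$.
5. $d+1$ limiters, with inputs $u$ and outputs $c$.

The $k$-th cell has gain $\beta_k=(4000L)^k$. We require $\varepsilon\le10^{-7}/\max_k\beta_k$. One more smallness condition is imposed in §4.6.

The signals $o,o_*,u,c,y$, taken in this order, are linear functions of the state. To obtain a system $\mathrm dz=\mu\,\mathrm dt+R\,\mathrm d\ell$, replace their differentials on the right sides by (10), and then eliminate $\mathrm dr,\mathrm dh,\mathrm d\nu_k$ successively. Conversely, that system implies (10) for the signals, in the same order. Its fluid paths therefore satisfy all the equations above.

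In a normal cycle, phase 1 feeds the stored data to the nodes. In phase 2 the nodes evaluate $F$ and $G$. In phase 3 they are cleared, while the result returns to the input latches. The limiters keep the feedback loop under control in all other states.

### 4.3 Rate bounds

Write $\pi=2\varepsilon\dot o_*$. Call the timers, nodes and latch coordinates *ordinary*. Each satisfies $\dot q=\dot J+x_q$, where $x_q$ is the rate of its own regulator. We call $\dot J$ its *free rate*.

**Lemma 7.** *$R$ is completely-S. On every fluid path, $|\pi|\le10^{-3}$, and every cell has $|\dot I|\le\beta/2$.*

*Proof.* Let $\sigma\in\{0,1\}$ and $x\ge0$. Put $\dot z=\sigma\mu+Rx$, and suppose that $\dot z_i\le0$ whenever $x_i>0$. Set

$$M=\max\{\sigma,\ \max_j|\dot c_j|,\ 1000|\pi|\}.$$

The clock equations give $x_1,x_2,x_3\le2M$. For an ordinary coordinate, both $x_q$ and $|\dot q|$ are at most $|\dot J|$. In particular $|\dot r|,|\dot h|\le400M$.

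Now argue by induction along the cells. The input of cell $k$ satisfies

$$|\dot I|\le L\cdot10^3\beta_{k-1}M=\beta_kM/4,\qquad\text{where }\beta_0=1.$$

If this cell is a node or a latch, its coordinates, regulators and output then have rates at most $10^3\beta_kM$ in absolute value, which continues the induction.

For a limiter we get $x_\pm\le\beta(\sigma+M/8)$, so $|\dot c_j|\le\sigma+M/8$. The choice of $\varepsilon$ gives $1000|\pi|\le M/5$. Hence $M\le8\sigma/7$.

If $\sigma=0$, this forces $x=0$, so $R$ is completely-S. The case $\sigma=1$ applies to fluid paths. ∎

### 4.4 Phases and cycles

Consider any fluid path. If all three clock coordinates are positive, they decrease at rate at least $0.99$. So $\min_jp_j$ reaches zero and stays there. Assume that this has happened.

Put $H=p_1+p_2+p_3$. When $H>0$, the clock is in exactly one *phase* $j$, defined by $p_j=0<p_{j+1}$. As long as $p_{j+1}>0$, we have $x_{j+1}=0$, so $p_j$ cannot leave zero. Its equation then determines $x_j$. This gives $\dot p_{j-1}>0$, and hence $x_{j-1}=0$. The rates are:

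| Phase | Active regulator | Falling coordinate | Rising coordinate |
|---|---|---|---|
| 1 | $x_1=1$ | $\dot p_2=-1$ | $\dot p_3=\rho+\pi$ |
| 2 | $x_2=1$ | $\dot p_3=-1+\pi$ | $\dot p_1=\rho$ |
| 3 | $x_3=1-\pi$ | $\dot p_1=-1$ | $\dot p_2=\rho-(1+\rho)\pi$ |

Thus phase $j$ is always followed by a full phase $j+1$, and $|\dot H|\le0.003$. On $\{H=0\}$, solving $\dot p=0$ gives $0.3\le x_j\le0.4$ for $j=1,2,3$.

Say that $r$ *drains* in phases 2 and 3, that $h$ and the nodes drain in phase 3, and that a latch drains in the two phases in which it does not hold. Assign $\beta=1$ to the timers. By Lemma 7, the free rate of an ordinary coordinate is at most

$$2\beta\ \text{ in every phase},\qquad-90\beta\ \text{ in its draining phases},\qquad-20\beta\ \text{ on }\{H=0\}.\tag{11}$$

In its holding phase, a latch has free rates in $[0.7\beta,1.3\beta]$. Its regulators are then constant, and by (10) so is its output.

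In a limiter, both coordinates decrease at rate at least $3\beta/4$ when both are positive. So $\min(q_+,q_-)$ reaches zero and stays there. After that, $c_j>u_j$ implies $q_+>0=q_-$, hence $x_+=0$ and $x_-\ge3\beta/4$. By symmetry,

$$c_j>u_j\Rightarrow\dot c_j\le-\tfrac34,\qquad c_j<u_j\Rightarrow\dot c_j\ge\tfrac34.\tag{12}$$

Put $\psi_j=p_j+2p_{j+1}$. Call a state *tame* if the following hold:

- $\min_jp_j=0$, and every limiter has a zero coordinate;
- every ordinary coordinate satisfies $q\le3\beta\psi_j$, where $j=1$ for output latches and $j=3$ otherwise.

**Lemma 8.** *Every fluid path becomes tame, and a tame path stays tame.*

*Proof.* Only the inequalities remain to be proved. The coordinate $q$ drains in the indicated phase $j$. In that phase $\dot\psi_j\ge-2.01$, and in the other two phases $\dot\psi_j\ge0.99$. By (11), $q-3\beta\psi_j$ has derivative at most $-\beta/2$ wherever it is positive. ∎

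A *cycle* consists of three consecutive full phases $1,2,3$ of a tame path, with endpoints $t_1<t_2<t_3<t_4$, such that the timers and nodes vanish at $t_1$.

Put $T=H(t_1)$. During the cycle, $H\in[0.99T,1.01T]$, and each phase lasts between $0.98T$ and $1.02T$. Tameness gives $q\le6\beta H$. By (11), every draining coordinate therefore vanishes within time $T/10$ of the start of the phase, and stays zero until the phase ends. In particular, every full phase 3 of a tame path is followed by a cycle.

Call a state *ready*, with *amplitude* $T>0$, if $p_2=T$, each output latch has both coordinates in $[\beta T/2,6\beta T]$, and all other coordinates vanish. A ready state is tame, starts a cycle, and has $y=c=u$. Its *datum* is $u/(\eta T)$.

**Lemma 9.** *In a cycle, put $\xi=(y(t_1)-y(t_2))/(\eta T)$ and $T'=H(t_4)$.*

*(a) We have*

$$T'=T\big(\rho^3+2(1-\rho^3)G(\xi)\big).\tag{13}$$

*Componentwise, $u$ moves monotonically to $0$ in phase 1, moves monotonically to $K\eta TF(\xi)$ in phase 2, and is constant in phase 3. All nodes are positive on $(t_1,t_2]$, all input latch coordinates on $(t_2,t_3]$, and all output latch coordinates on $(t_3,t_4]$.*

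*(b) Suppose that $u(t_1),c(t_1)\in[0,2\eta T]^{d+1}$. Then the final state is ready, with datum $(KT/T')F(\xi)$ and with output latch coordinates in $[0.6\beta T',2\beta T']$. If the initial state is also ready, its datum is $\xi$.*

*Proof.* (a) In phase 1, $r=h=t-t_1$, and the phase lasts exactly $T$. In phase 2, $h=T$, the signal $y$ is held, and $r$ falls to zero at rate $100$.

During these two phases, a node is the one-dimensional reflection of

$$J(t)=I(t)-I(t_1)+\beta r(t).$$

By Lemma 7, $J$ increases strictly from $0$ in phase 1, and then decreases until $r=0$. After that, $J$ is constant until $t_3$, by induction along the nodes. Thus $\nu=J^+$ throughout $[t_1,t_3]$. Once $r=0$, we get $\nu_k=\bar\nu_k$ in (9), with $\bar y=\eta T\xi$.

A readout node has $I(t_1)=0$, so its output is $J^+-J=J^-$. Hence $(o,o_*)$ vanishes in phase 1, and increases to $T(F(\xi),G(\xi))$ in the first $T/100$ of phase 2. It is zero again at $t_4$.

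In phase 1, the two coordinates of an output latch have the same negative free rate. Their difference therefore moves monotonically to zero. Both stay zero in phase 2, so that $u=K\eta o$ there. In phase 3 the latch holds. Positivity of the latch coordinates follows from their positive free rates while holding.

Finally, the table gives

$$t_3-t_2=\rho T+2\varepsilon TG(\xi),\qquad t_4-t_3=\rho(t_3-t_2),$$

$$T'=\rho(t_4-t_3)+2\varepsilon(1+\rho)TG(\xi).$$

Since $\varepsilon(1+\rho+\rho^2)=1-\rho^3$, this is (13).

(b) By (a) and (12), $u$ and $c$ stay in $[0,2\eta T]^{d+1}$. In each phase, $u$ is constant after time $T/10$. By (12), $c=u$ after time $T/5$, so the limiters vanish.

The input latches are zero at $t_2$ and at $t_4$. Thus $y(t_2)=u(t_2)=0$, which identifies $\xi$ when the initial state is ready. In phase 3 the output latch coordinates rise from zero at rates in $[0.7\beta,1.3\beta]$. This gives the stated bounds and the final ready state. ∎

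### 4.5 Mortality implies stability

Suppose the program is mortal. By Lemma 8, we may take a fluid path that is tame from time $0$.

The component of $\{H>0\}$ containing $0$, if there is one, contains infinitely many full phases. Any other component has no first phase, because $p_{j+1}$ decreases during phase $j$ and so cannot start from zero. Hence, after a finite time, every instant with $H>0$ lies in a cycle that is preceded by a cycle.

At these instants, Lemma 9(a) gives $0\le u_j\le2\eta H$. This also holds when $H=0$, since tameness then makes all ordinary coordinates vanish. By (12) and the bound on $\dot H$, eventually $0\le c_j\le2\eta H$ as well. From then on, $H=0$ implies $z=0$.

Suppose that $H$ never vanishes after this time. By Lemma 9(b), successive cycles eventually start from ready states. Their amplitudes $T_n$ and data $\xi_n=(v_n,s_n)$ satisfy (13) and

$$\xi_{n+1}=\frac{KT_n}{T_{n+1}}F(\xi_n).$$

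If all the $v_n$ were positive, (F2) would give $T_{n+1}=KT_n$ and $s_{n+1}=f(s_n)$ for all $n$. This contradicts mortality.

So some $v_n$ is zero. By (F1), $F$ and $G$ vanish from then on, and $T_{n+1}=\rho^3T_n$. The cycle lengths are summable, so $H$ reaches zero in finite time. This contradiction proves stability.

### 4.6 Robustness implies instability

Call a set $B$ of coordinates a *cut* if it omits at least one clock coordinate, and also omits one of these three layers entirely: the nodes, the input latches, or the output latches. Let $E_B$ be the matrix of absolute values of the entries of $R_{BB}-\mathrm{Id}$.

Our last requirement on $\varepsilon$ is that

$$E_B\text{ has spectral radius less than }1\text{ for every cut }B.\tag{14}$$

To see that this is possible, take $\varepsilon=0$. Then $R$ has unit diagonal, and the clock rows involve only clock regulators. By (10), every directed cycle of off-diagonal dependencies is the three-cycle of the clock, or lies within one limiter, or passes through all three layers.

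So for a cut, $E_B$ is block triangular. Its diagonal blocks are zero, except for limiter blocks, which have spectral radius $1-1/\beta$. By continuity, (14) holds for all small $\varepsilon$. It is decidable for rational data, so a suitable $\varepsilon$ can be found by search.

Let $\Omega$ be the relatively open set of states whose zero coordinates form a cut.

**Lemma 10.** *For each compact $\mathcal C\subset\Omega$ there is $C_1\ge1$ such that the following holds for all small $\delta$. Let $\bar z:[0,4]\to\mathcal C$ be a fluid path, and let $z$ be a solution with $|z(0)-\bar z(0)|\le\delta$ and $|e|\le\delta$. Then $|z-\bar z|\le C_1\delta$ on $[0,4]$.*

*Proof.* Choose $b>0$ such that $\{i:w_i\le3b\}$ is a cut for every $w\in\mathcal C$. By (1), we can divide $[0,4]$ into a fixed number of intervals on which both paths oscillate by less than $b$.

Suppose the paths are at distance $D\le b$ at the start $s$ of one such interval. Then only regulators in the cut $B=\{i:\bar z_i(s)\le3b\}$ can increase on it. Let $\Theta_i$ be the largest difference, over the interval, between the increments of $\ell_i$ and $\bar\ell_i$ from time $s$.

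In dimension one, the regulator is a running maximum, so it is $1$-Lipschitz in the driving path. Applying this to each coordinate gives

$$\Theta\le(D+2\delta)\mathbf 1+E_B\Theta.$$

By (14), $|\Theta|\le C(D+\delta)$. The same bound follows for $|z-\bar z|$ on the interval. Iterate over the intervals. ∎

**Lemma 11.** *There are $C_1,C_2$ such that the following holds for all small $\delta$. Let $w$ be ready, with amplitude $1$ and datum $(v,s)$, where $v\in[1/2,2]$ and $s$ is in the core. Let $z$ be a solution with $|z(0)-w|\le C_1\delta$ and $|e|\le\delta$ on $[0,4]$.*

*Then $H\ge1/2$ on $[0,4]$. Moreover, there are $t'\in[2,4]$ and a ready state $w'$, with amplitude $T'$ and datum $\xi'$, such that*

$$|z(t')-w'|\le C_1\delta,\qquad|T'-K|+|\xi'-(1,f(s))|\le C_2\delta.$$

*Proof.* Consider all fluid paths on $[0,4]$ that start from ready states of amplitude $1$. The union of their ranges is compact, and by Lemma 9(a) it lies in $\Omega$. Take $C_1$ from Lemma 10 for a compact neighbourhood $\mathcal C\subset\Omega$ of this union.

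Let $\bar z$ and $\hat z$ be fluid paths from $w$ and $z(0)$ respectively. Lemma 10 gives $|\hat z-\bar z|\le C_1^2\delta$, so $\hat z$ stays in $\mathcal C$. A second application gives $|z-\hat z|\le C_1\delta$. In particular $H\ge1/2$ along $z$.

By Lemma 9 and (F3), $\bar z$ ends its cycle at a time $t_4$, in a ready state of amplitude $K$ and datum $(1,f(s))$. Halfway through phase 3, all its coordinates vanish except $p_1,p_2$ and the output latches.

The corresponding coordinates of $\hat z$ are then $O(\delta)$. Within a further time $O(\delta)$, its coordinate $p_3$ reaches zero, so that $\hat z$ is in phase 3 and $u$ is held. By (11) and (12), its timers, nodes, input latches and limiters also vanish within time $O(\delta)$. They stay zero until $p_1$ vanishes, at a time $t'=t_4+O(\delta)$.

The state $w'=\hat z(t')$ is within $O(\delta)$ of $\bar z(t_4)$. The margins in Lemma 9(b) show that it is ready. ∎

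We now prove part 3 of Proposition 6. Let $w_0$ be the ready state of amplitude $1$ and datum $\xi_0=(1,s_0)$ in which the $j$-th output latch has $q_-=\beta$ and $q_+=\beta+\eta\xi_{0,j}$. Suppose that $|z(0)-w_0|\le\delta$ and $|e(t)|\le\delta(1+t)^\alpha$. Put

$$\theta=\rho^{1-\alpha},\qquad\delta_n=10\delta\theta^n/\varepsilon.$$

The program is $\theta$-robust by hypothesis. Note that $K>1/\rho$.

For small $\delta$ we construct times $t_n$, with $t_0=0$, and ready states $w_n$, with amplitudes $T_n$ and data $(v_n,s_n)$, such that

$$|z(t_n)-w_n|\le C_1\delta_nT_n,\qquad T_{n+1}\ge T_n/\rho,\qquad2T_n\le t_{n+1}-t_n\le4T_n,$$

$$|(v_{n+1},s_{n+1})-(1,f(s_n))|\le C_2\delta_n.$$

Assume the construction has reached stage $n$. By robustness, $s_n$ is in the core, and $v_n\in[1/2,2]$. Summing a geometric series gives $t_n+4T_n\le4T_n/\varepsilon$. So the rescaled path $z(t_n+T_n\,\cdot)/T_n$ has error on $[0,4]$ at most

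$$2\delta(5T_n/\varepsilon)^\alpha/T_n\le10\delta T_n^{\alpha-1}/\varepsilon\le\delta_n.$$

Lemma 11 supplies stage $n+1$, because $\delta_nT_n\le\delta_{n+1}T_{n+1}$. It also gives $H\ge T_n/2$ on $[t_n,t_{n+1}]$. Therefore

$$H(t)\ge\varepsilon t/8\qquad\text{for all }t.$$

Finally, append one or more coordinates with equation

$$\mathrm dq=\mathrm dH-\tfrac\varepsilon{16}\,\mathrm dt+\mathrm d\ell_q,$$

where $\mathrm dH$ stands for the sum of the three clock rows. This reaches any prescribed larger dimension. The new coordinates do not affect the old ones. The enlarged matrix is block triangular with a new identity block, so it remains completely-S.

In the mortal case, the old coordinates are eventually zero by Lemma 1, and then the new ones drain to zero. In the robust case,

$$q(t)\ge H(t)-H(0)-\varepsilon t/16-|e(t)|,$$

so $\liminf q(t)/t>0$ for small $\delta$. All coefficients were given by explicit semialgebraic formulas. This proves Proposition 6. ∎

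## 5. Proofs of the main results

**Theorems A and B.** Apply Proposition 6 to the programs of Lemma 5, in dimension $N-1$. Then apply Lemma 3 with

$$\kappa^{-1}=100\big(1+\max_{i,j}\{|\mu_i|,|R_{ij}|\}\big).$$

This computes a rational matrix $A$ with entries in $[0.99,1.01]$. If the machine halts, $(-\mathbf 1,A)$ is stable. Otherwise it is $3/4$-unstable at a computed rational point. Proposition 4 and Lemma 1 give all the assertions. ∎

**Theorem C.** For real $m\ge2$, define a one-dimensional program on $[0,m+3]$, rescaled to $[0,1]$, by

$$f(s)=s+2\ \text{ on }[0,m+\tfrac12],\qquad f(s)=1\ \text{ on }[m+\tfrac34,m+\tfrac54],$$

with $s_0=1$ and $\gamma=1/8$.

Every orbit halts or visits $1$. If $m$ is an odd integer, the orbit of $1$ halts at $m+2$, so the program is mortal. If $m$ is an even integer, that orbit is $1,3,\dots,m+1,1,\dots$. It stays at distance at least $1/4$ from the endpoints of the boxes, and each reset erases earlier errors. So the program is $1$-robust.

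Proposition 6 and Lemma 3 give a semialgebraic family of positive matrices $A(m,\varepsilon)$. For each integer $m\ge2$ and all sufficiently small $\varepsilon$, the problem $(-\mathbf 1,A(m,\varepsilon))$ is stable if $m$ is odd and $1$-unstable if $m$ is even. By Lemma 2 and Proposition 4, coexistence or exclusion, respectively, holds on a whole neighbourhood of $A(m,\varepsilon)$.

Suppose that $S$ misclassifies no open set. Then $S$ is dense in each coexistence neighbourhood. It has empty interior in each exclusion neighbourhood, and so, being definable, it is nowhere dense there [vdD]. Hence the definable set

$$\{m\ge2:\ A(m,\varepsilon)\in\operatorname{int}\overline S\ \text{ for all sufficiently small }\varepsilon>0\}$$

contains every odd integer $m\ge 3$ and no even integer. But a definable subset of $\mathbb R$ is a finite union of points and intervals. This is a contradiction. ∎

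**Corollary D.** Finiteness in the halting case was shown in the proof of Proposition 4.

In the nonhalting case, there is $n\ge1$ such that, with positive probability, $X_N(k)<a$ for all $k\ge n$. Since $X(n)$ has a density, the states from which $X_N$ has a positive chance of staying below $a$ forever form a set of positive Lebesgue measure. The chain enters that set in one step with positive probability. So $E\tau_a=\infty$.

Each event $\{\tau_a>k\}$ is defined by finitely many strict inequalities between computable continuous functions of Gaussian variables. Hence $E\tau_a=\sum_{k\ge0}P(\tau_a>k)$ can be computably approximated from below.

Suppose a computable function $\Phi(A)$ bounded $E\tau_a$ in the halting cases. Run the Turing machine, and in parallel search for a lower approximation to $E\tau_a$ that exceeds $\Phi(A)$. Exactly one of the two procedures terminates. This would decide the halting problem. ∎
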